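\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand\E{{\mathbf{E}}}
\newcommand\Ent{{\mathbf{H}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\eps{\varepsilon}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Alt{\operatorname{Alt}}
\newcommand\diam{\operatorname{diam}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title{Entropy increments and the diameter of the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the symmetric or alternating group of degree $n$. Babai's conjecture predicts that every connected Cayley graph of $G$ has diameter $n^{O(1)}$, and Helfgott and Seress proved the bound $\exp(O(\log^4 n\log\log n))$. We improve this to $\exp(O(\log^3 n/\log\log n))$. We measure growth by the Shannon entropy of the images of a list of points, and show that a small increment in this entropy yields a short word of small support.

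When the generating set has at least $\exp(\log^{15} n)$ elements, we obtain the stronger bound $\exp(O(\log^2 n\log\log n))$.
\end{abstract}

\maketitle

\section{Introduction}

This paper applies Shannon entropy, used in inverse sumset theory by Tao \cite{tao}, to the problem of bounding the diameters of Cayley graphs of symmetric groups.

\subsection{Diameters of permutation groups: a quick review}

If $A$ generates a finite group $G$, let $B(\ell)$ be the set of words of length at most $\ell$ in $A\cup A^{-1}$. Let $\diam(G,A)$ be the least $\ell$ with $B(\ell)=G$, and let $\diam(G)$ be the maximum of this quantity over all $A$. We write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$ for an absolute constant $C$.

Babai's conjecture \cite{bs92} states that $\diam(G)\le(\log|G|)^{O(1)}$ for every non-abelian finite simple group. For $\Alt(n)$ this is the older conjecture that the diameter is polynomial in $n$. Babai and Seress \cite{bs88} proved the bound $\exp((1+o(1))\sqrt{n\log n})$ for $\Alt(n)$ and $\Sym(n)$. Helfgott and Seress \cite{hs} reduced it to
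\begin{equation}\label{hsbound}
\exp(O(\log^4n\log\log n)),
\end{equation}
and Helfgott \cite{h} gave a second proof with one more factor of $\log\log n$. To our knowledge \eqref{hsbound} is the best previous bound for arbitrary generators. See \cite{emst} for recent applications of diameter bounds.

We shall use three known theorems. The first reduces the problem to finding one element of small support.

\begin{theorem}[Small support criterion]\label{bbs}
Let $A$ generate $G\in\{\Alt(n),\Sym(n)\}$. If $B(\ell)$ contains a non-identity element that moves at most $n/4$ points, then $\diam(G,A)\le n^{O(1)}\ell$.
\end{theorem}

\begin{proof}
Apply the main theorem of Babai, Beals and Seress \cite{bbs} to $A$ with this element adjoined.
\end{proof}

The other two concern primitive groups and depend on the classification of finite simple groups. Call a primitive group $\Lambda$ \emph{large} if
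$$\Alt(m)^\rho\le\Lambda\le\Sym(m)\wr\Sym(\rho)$$
for some $m\ge7$ and $\rho\ge1$, where $\Lambda$ acts on $\rho$-tuples of $t$-element subsets of $\{1,\dots,m\}$ with $1\le t\le m/2$. Otherwise call it \emph{small}. A large group has degree $\binom mt^\rho\ge m^\rho\ge\rho m$. It also acts faithfully on $V:=\{1,\dots,\rho\}\times\{1,\dots,m\}$, permuting the $\rho$ \emph{rows} of $V$ transitively.

\begin{theorem}[Primitive groups]\label{prim}
Let $\Lambda$ be primitive of degree $k\ge2$.
\begin{itemize}
\item[(i)] If $\Lambda$ is small, then $|\Lambda|\le\exp(O(\log^2k))$.
\item[(ii)] The composition length of $\Lambda$ is at most $\frac83\log_2k$.
\end{itemize}
\end{theorem}

\begin{proof}
For (i), see Mar\'oti \cite[Theorem 1.1]{maroti}; wreath products with $m\le6$ have order at most $720^\rho\rho!$, with $\rho\le\log_2k$. For (ii), see \cite{gprv}.
\end{proof}

\subsection{Entropy along a list of points}

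From now on $G$ is $\Alt(n)$ or $\Sym(n)$, acting on the left on $\Omega:=\{1,\dots,n\}$, and $A$ is a generating set. We may assume that $n$ exceeds a large absolute constant. We fix $\eps:=10^{-3}$.

\begin{definition}[Entropy of a list]
For $X\subset\Omega$, let $N_\ell(X)$ be the group generated by the elements of $B(\ell)$ that fix $X$ pointwise. Given a list $P=(x_1,\dots,x_p)$ of distinct points, let $O_i(\ell)$ be the orbit of $x_i$ under $N_\ell(\{x_1,\dots,x_{i-1}\})$, and put
$$\Ent_\ell(P):=\sum_{i=1}^p\log|O_i(\ell)|.$$
\end{definition}

This quantity is non-decreasing in $\ell$ and is at most $p\log n$. It is the Shannon entropy of the images of $P$ under a short random word. Indeed, for each $y\in O_i(\ell)$ choose an element of $B(n\ell)$ that fixes $x_1,\dots,x_{i-1}$ and sends $x_i$ to $y$. Let $\sigma_i$ be uniform among these elements, independently for each $i$. The restriction of $\sigma_1\cdots\sigma_p$ to $P$ determines $\sigma_1,\dots,\sigma_p$ in turn, so it has entropy $\Ent_\ell(P)$. In particular,
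\begin{equation}\label{transversal}
B(n^2\ell)\text{ contains }\exp(\Ent_\ell(P))\text{ elements with distinct restrictions to }P.
\end{equation}

In \cite{tao}, entropy takes the place of cardinality, and a small increase of entropy under addition is shown to force closeness to a structured uniform distribution. The argument of Section \ref{large-sec} has a similar shape. If the entropy of a list increases only slightly when words are lengthened, then after conditioning we obtain a nearly uniform distribution on a product of symmetric groups. From that distribution we extract exact copies of $\Alt(5)$.

\subsection{Main results}

\begin{theorem}[Diameter bound]\label{main}
If $G$ is $\Alt(n)$ or $\Sym(n)$, then
$$\diam(G)\le\exp\left(O\left(\frac{\log^3n}{\log\log n}\right)\right).$$
\end{theorem}

We prove this in Section \ref{main-sec}. It falls short of Babai's conjecture, which we do not settle.

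\begin{corollary}[Transitive groups]
Every transitive permutation group of degree $n$ has diameter at most $\exp(O(\log^3n))$.
\end{corollary}

\begin{proof}
By \cite{bs92}, the diameter is at most $\exp(O(\log^3n))\diam(\Alt(m))^{O(1)}$, where $\Alt(m)$ is the largest alternating composition factor. Now apply Theorem \ref{main}.
\end{proof}

\subsection{The case of large generating sets}

The third power of $\log n$ comes from an induction on the degree. This induction can be avoided once a modest amount of entropy is available.

\begin{theorem}[Large generating sets]\label{large}
If $A$ generates $G\in\{\Alt(n),\Sym(n)\}$ and $|A|\ge\exp(\log^{15}n)$, then
$$\diam(G,A)\le\exp(O(\log^2n\log\log n)).$$
\end{theorem}

We prove this in Section \ref{large-sec}. For arbitrary $A$, it bounds the diameter by $R\exp(O(\log^2n\log\log n))$, where $R$ is any radius with $|B(R)|\ge\exp(\log^{15}n)$.

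\subsection{Sources of the method}

The overall scheme for Theorem \ref{main} is that of Helfgott and Seress \cite{hs}: lengthen a list of points with long orbits, use its setwise stabiliser, and descend to a smaller degree when the list cannot be lengthened. Section \ref{bochert-sec} is an entropy form of Bochert's classical commutator argument. Section \ref{support-sec} replaces Wielandt's use of cycles of distinct prime lengths by copies of $\Alt(5)$, and combines kernels by commutators as in \cite{bs92,h}. Lemma \ref{split} adapts Babai's splitting lemma \cite{babai}, in the form used in \cite{hs}. The count of conjugates in Proposition \ref{inverse} also goes back to \cite{hs}.

Two new ingredients account for the improvements. Proposition \ref{bochert} uses words of bounded length and tolerates a loss of $p^{2\eps p}$. As a result each lengthening of the list costs only $n^{O(1)}$, and each descent divides the degree by $p^\eps$. The entropy increment argument of Section \ref{large-sec} then removes the descent for large generating sets.

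\section{An entropy version of Bochert's lemma}\label{bochert-sec}

We use the same letter for a list and for its underlying set. Throughout, $P$ and $P'$ are disjoint subsets of $\Omega$, of sizes $p$ and $p'$.

\begin{definition}[Near uniformity]
A set $Y\subset G$ is \emph{nearly uniform on $(P,P')$} if there is a partition of $P$ into parts $P_a$, of sizes $p_a$, with the following properties.
\begin{itemize}
\item[(i)] All but at most $\eps p$ points of $P$ lie in parts of size at least $p^{1/4}$.
\item[(ii)] The elements of $Y$ preserve each $P_a$, fix $P'$ pointwise, and have distinct restrictions to $P$.
\item[(iii)] $\log|Y|\ge\sum_a\log p_a!-2\eps p\log p$.
\end{itemize}
\end{definition}

\begin{definition}[Frame]
Let $Z\subset\Omega$, and let $\Delta_1,\dots,\Delta_r$ be disjoint five-element subsets of $Z$. An \emph{$r$-frame on $Z$} is a subset of $G$ consisting of one permutation for each $i\le r$ and each $q\in\Alt(\Delta_i)$. This permutation agrees with $q$ on $\Delta_i$ and fixes $Z\setminus\Delta_i$ pointwise.
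\end{definition}

Nothing is assumed about the action of a frame outside $Z$.

\begin{proposition}[Extraction of a frame]\label{bochert}
Suppose that $Y\subset B(L)$ is nearly uniform on $(P,P')$, and that $p$ exceeds a large absolute constant. Then $B(480L)$ contains a $\lfloor\eps p/5\rfloor$-frame on $P\cup P'$.
\end{proposition}

\begin{proof}
We find the sets $\Delta_i\subset P$ one at a time. Let $Z_0$ be the union of those already found, so that $|Z_0|\le\eps p$. Pass to a subset $Y'\subset Y$ of size at least $p^{-\eps p}|Y|$ whose elements all agree on $Z_0$. Let $\sigma$ be uniform on $Y'$. For $x\in P_a$ and $U\subset P\setminus\{x\}$, set
$$\delta(x,U):=\log p_a-\Ent(\sigma x\mid\sigma|_U).$$
This is non-negative and non-decreasing in $U$.

Give the points of $P$ independent uniform labels in $[0,1]$, and reveal their images under $\sigma$ in increasing order of label. Let $U_{x,\tau}$ be the set of points other than $x$ with label less than $\tau$. Averaging the chain rule over the labels, and using $p_a!\ge(p_a/e)^{p_a}$, we obtain
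$$\sum_{x\in P}\int_0^1\E\,\delta(x,U_{x,\tau})\,d\tau=\sum_ap_a\log p_a-\log|Y'|\le p+3\eps p\log p\le4\eps p\log p.$$

Now take $x$ uniform in $P$, and split $P\setminus\{x\}$ uniformly at random into two sets $U$ and $W$. By monotonicity in $\tau$,
$$\E\,\delta(x,U)=\E\,\delta(x,W)\le8\eps\log p.$$
By Markov's inequality, with probability at least $1-129\eps>0$ the point $x$ lies in a part of size at least $p^{1/4}$ and both $\delta(x,U)$ and $\delta(x,W)$ are at most $\frac18\log p$. Fix such $x,U,W$. Then
$$\Ent(\sigma x\mid\sigma|_U),\ \Ent(\sigma x\mid\sigma|_W)\ge\tfrac18\log p\ge\log4.$$

Hence four elements of $Y'$ agree on $U$ and take distinct values at $x$. Their quotients give $g_1,g_2,g_3\in(Y')^{-1}Y'$ that fix $U\cup Z_0\cup P'$ pointwise and send $x$ to three distinct points $y_1,y_2,y_3\in W$. In the same way we find $h\in(Y')^{-1}Y'$ that fixes $W\cup Z_0\cup P'$ pointwise and sends $x$ to a point $z\in U$.

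On $P\cup P'$, the supports of $g_j$ and $h$ meet exactly in $x$. So $g_jhg_j^{-1}h^{-1}$ acts on $P\cup P'$ as a $3$-cycle with support $\{x,z,y_j\}$. These three $3$-cycles generate $\Alt(\Delta)$, where $\Delta:=\{x,z,y_1,y_2,y_3\}$. Each point of $\Delta$ is moved by $h$ or by some $g_j$, so $\Delta$ is disjoint from $Z_0$. The commutators lie in $B(8L)$, and products of at most $60$ of them realise all of $\Alt(\Delta)$.
\end{proof}

\section{Uniformisation}

We give two ways of producing nearly uniform sets. The first applies when all orbits along the list are long.

\begin{lemma}[Uniformisation along long orbits]\label{unif1}
Suppose that $|O_i(\ell)|\ge np^{-\eps}$ for all $i\le p$, and that $p'\log n\le\eps p\log p$. Then $B(2n^2\ell)$ contains a set that is nearly uniform on $(P,P')$.
\end{lemma}

\begin{proof}
The set in \eqref{transversal} has at least $n^pp^{-\eps p}$ elements. There are at most $n^p/p!$ possible images of the set $P$, and at most $n^{p'}\le p^{\eps p}$ possible restrictions to $P'$. So at least $p!\,p^{-2\eps p}$ of the elements agree in both respects. Multiply them on the left by the inverse of one of them, and use the partition of $P$ with one part.
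\end{proof}

The second way allows orbits of any size, provided that they are nested.

\begin{definition}[Chain]
A \emph{chain over $X$ at scale $\ell$} is a list $(y_1,\dots,y_s)$ of distinct points outside $X$ such that, for each $i<s$, the point $y_{i+1}$ lies in the orbit of $y_i$ under $N_\ell(X\cup\{y_1,\dots,y_{i-1}\})$. A list is \emph{made of chains at scale $\ell$} if it is a concatenation of such chains, each taken over the union of its predecessors.
\end{definition}

A chain remains a chain at every larger scale.

\begin{lemma}[Uniformisation from a small increment]\label{unif2}
Let $p\ge\log^{11}n$, and let $P$ be made of at most $3\sqrt p$ chains at scale $\ell$. Suppose that
\begin{equation}\label{incr}
\Ent_{5n^4\ell}(P)-\Ent_\ell(P)+p'\log n\le\eps p\log p.
\end{equation}
Then $B(2n^2\ell)$ contains a set that is nearly uniform on $(P,P')$.
\end{lemma}

\begin{proof}
Consider the total number of orbits of the groups $N_{\ell'}(X)$, where $X$ runs over the $p$ proper initial segments of $P$. This number is at most $n^2$ and is non-increasing in $\ell'$. So there is $\ell_1\in[\ell,5n^4\ell]$ such that $N_{\ell_1}(X)$ and $N_{\ell_1+4n^2\ell}(X)$ have the same orbits for every such $X$.

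If $w\in B(2n^2\ell)$ preserves the set $X$, then conjugation by $w^{\pm1}$ carries $N_{\ell_1}(X)$ into $N_{\ell_1+4n^2\ell}(X)$. Therefore
\begin{equation}\label{permute}
w\text{ permutes the orbits of }N_{\ell_1}(X).
\end{equation}

Write $O_i:=O_i(\ell_1)$. Along each chain we have $O_{i+1}\subset O_i$. Cut each chain into maximal runs on which $\lfloor\log_2|O_i|\rfloor$ is constant, and call these runs $P_1,\dots,P_b$, in order. Then $b\ll\sqrt p\log n$. Since $p\ge\log^{11}n$, we have $bp^{1/4}\le\eps p$ and $b\log n\le p$. In particular the partition has property (i).

Let $E_a$ be the orbit $O_i$ at the first point of $P_a$. Then $P_a\subset E_a$, and $|E_a|\le2|O_i|$ whenever $x_i\in P_a$.

Start with the set in \eqref{transversal}. We refine it so that its elements agree on the image of the set $P_1$, then on the image of $P_2$, and so on. Suppose that they agree on the images of $P_1,\dots,P_{a-1}$, and fix one of them, $g_0$. For any other one, $g$, the element $w=g_0^{-1}g$ preserves $P_1\cup\dots\cup P_{a-1}$. By \eqref{permute}, $wE_a$ is one of at most $n$ sets. So the number of possibilities for $wP_a$ is at most
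$$n\binom{|E_a|}{p_a}\le\frac{n2^{p_a}}{p_a!}\prod_{x_i\in P_a}|O_i|.$$
We keep the most popular one. Finally, we keep the most popular restriction to $P'$.

The logarithm of the number of remaining elements is at least
$$\Ent_\ell(P)-\Ent_{\ell_1}(P)+\sum_a\log p_a!-b\log n-p\log2-p'\log n.$$
By \eqref{incr}, this is at least $\sum_a\log p_a!-2\eps p\log p$. Multiplying on the left by the inverse of one remaining element gives the required set.
\end{proof}

\section{Elements of small support}\label{support-sec}

In this section $T\subset B(L)$ is an $r$-frame on $Z$, and $\Gamma:=\langle T\rangle$. The \emph{length} of an element of $\Gamma$ is its word length in $T\cup T^{-1}$. Restriction to $Z$ gives a surjection
$$\pi=(\pi_1,\dots,\pi_r):\Gamma\to Q_1\times\dots\times Q_r,\qquad Q_i:=\Alt(\Delta_i).$$
For $J\subset\{1,\dots,r\}$ we write $\pi_J$ for the corresponding map to $Q_J:=\prod_{i\in J}Q_i$.

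The kernel $K$ of $\pi$ is the pointwise stabiliser of $Z$ in $\Gamma$. Every value of $\pi$ is attained at length at most $r$. By Lemma \ref{schreier}, $K$ is therefore generated by elements of length at most $2r+1\le n$, and so
\begin{equation}\label{kernel}
K\le N_{nL}(Z).
\end{equation}

We say that a subgroup $M\le\Gamma$ \emph{covers $i$ at cost $\lambda$} if its elements of length at most $\lambda$ map onto $Q_i$ under $\pi_i$. If $\pi_i(M)=Q_i$ and $M$ is generated by elements of length at most $\lambda$, then $M$ covers $i$ at cost $60\lambda$.

\begin{lemma}[Combining kernels]\label{combine}
\begin{itemize}
\item[(i)] If $k$ normal subgroups of some subgroup of $\Gamma$ each cover $i$ at cost $\lambda$, then their intersection covers $i$ at cost $4k^2\lambda$.
\item[(ii)] Let $\Gamma_0>\dots>\Gamma_s$ be subgroups of $\Gamma$ with $s\ge1$ and $[\Gamma:\Gamma_s]\le n$. Let $M_a$ be the normal core of $\Gamma_a$ in $\Gamma_{a-1}$. If every $M_a$ covers $i$ at cost $\lambda\ge4n^2$, then the core of $\Gamma_s$ in $\Gamma_0$ covers $i$ at cost $n^7\lambda$.
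\end{itemize}
\end{lemma}

\begin{proof}
Every element of $\Alt(5)$ is a commutator. Hence if two subgroups normalise each other and both cover $i$ at cost $\lambda$, then their intersection covers $i$ at cost $4\lambda$. Applying this along a binary tree of depth $\lceil\log_2k\rceil$ proves (i).

For (ii), let $R_a$ be the core of $\Gamma_s$ in $\Gamma_a$, so that $R_{s-1}=M_s$. Suppose that $1\le a<s$ and that $R_a$ covers $i$ at cost $\lambda_a\ge\lambda$. Put $k:=[\Gamma_{a-1}:\Gamma_a]\ge2$.

By Lemma \ref{schreier}, $\Gamma_{a-1}$ is generated by elements of length at most $2n$. So the left cosets of $\Gamma_a$ in $\Gamma_{a-1}$ have representatives $h$ of length at most $2n^2$. Each $hR_ah^{-1}$ covers $i$ at cost $2\lambda_a$.

The groups $M_a$ and $hR_ah^{-1}$ are both normal in $h\Gamma_ah^{-1}$. So their intersection is normal in $M_a$ and covers $i$ at cost $8\lambda_a$. These $k$ intersections meet in $R_{a-1}$. By (i), $R_{a-1}$ covers $i$ at cost $32k^2\lambda_a\le k^7\lambda_a$. The product of the indices $k$ is at most $n$, and (ii) follows.
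\end{proof}

For each $x\in\Omega$, fix an unrefinable series $\Gamma=\Gamma_0>\dots>\Gamma_s=\Gamma_x$ ending at the stabiliser of $x$. We call each pair $(\Gamma_{a-1},\Gamma_a)$ a \emph{layer at $x$}. Its \emph{kernel} is the core $M$ of $\Gamma_a$ in $\Gamma_{a-1}$. The group $\Lambda:=\Gamma_{a-1}/M$ is primitive of degree $k:=[\Gamma_{a-1}:\Gamma_a]$, and we call the layer small or large according to the type of $\Lambda$. The degrees of the layers at $x$ have product at most $n$.

\begin{lemma}[From layers to the diameter]\label{criterion}
Let $\lambda\ge4n^2$. Suppose that, for each $x$, all but at most $r/4$ of the indices $i$ are covered at cost $\lambda$ by the kernel of every layer at $x$. Then $\diam(G,A)\le n^{O(1)}\lambda L$.
\end{lemma}

\begin{proof}
By averaging, some index $i$ has this property for at least $3n/4$ points $x$. For each such $x$, Lemma \ref{combine}(ii) shows that the pointwise stabiliser of the orbit $\Gamma x$ covers $i$ at cost $n^7\lambda$. (This is trivial if $\Gamma$ fixes $x$.) These stabilisers are normal in $\Gamma$, so their intersection covers $i$ at cost $4n^9\lambda$. We thus have a non-identity element of $B(4n^9\lambda L)$ fixing at least $3n/4$ points, and Theorem \ref{bbs} applies.
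\end{proof}

Let $D(m)$ be the largest diameter of an alternating or symmetric group of degree at most $m$.

\begin{lemma}[Covering in one layer]\label{layer}
For each $x$ there is a set $I(x)$ of at least $r-\log_5n$ indices with $\pi_{I(x)}(\Gamma_x)=Q_{I(x)}$. For any layer $(\Gamma',\Gamma'')$ at $x$, with kernel $M$, primitive group $\Lambda$ and degree $k$, the following hold.
\begin{itemize}
\item[(i)] We have $\pi_i(M)=Q_i$ for all but at most $\frac83\log_2k$ indices $i\in I(x)$.
\item[(ii)] If the layer is small and $\pi_i(M)=Q_i$, then $M$ covers $i$ at cost $\exp(O(\log^2n))$.
\item[(iii)] If the layer is large, with parameters $m$ and $\rho$, then the image of $K\cap\Gamma'$ in $\Lambda$ is transitive, and $m\le|Kx|$. If also $\pi_i(M)=Q_i$, then $M$ covers $i$ at cost $\exp(O(\log^2n))D(m)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $W_i$ be the image under $\pi_i$ of the subgroup of $\Gamma_x$ on which $\pi_1,\dots,\pi_{i-1}$ are trivial. Then
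$$\prod_i[Q_i:W_i]=[\pi(\Gamma):\pi(\Gamma_x)]\le n.$$
Proper subgroups of $\Alt(5)$ have index at least $5$. So $I(x):=\{i:W_i=Q_i\}$ has the required size. Adjusting one coordinate at a time shows that $\pi_{I(x)}(\Gamma_x)=Q_{I(x)}$.

For $i\in I(x)$, the group $\pi_i(M)$ is normal in $\pi_i(\Gamma')=Q_i$, so it is trivial or all of $Q_i$. If $J$ is the set of indices in $I(x)$ for which it is trivial, then $Q_J$ is a quotient of $\Lambda$. Theorem \ref{prim}(ii) now gives (i).

For a small layer, $M$ has index at most $n|\Lambda|$ in $\Gamma$. So (ii) follows from Theorem \ref{prim}(i) and Lemma \ref{schreier}.

Suppose that the layer is large. The order of $\Gamma'/(K\cap\Gamma')$ divides $60^r$, whereas $7$ divides $|\Lambda|$. The image of $K\cap\Gamma'$ is therefore a non-trivial normal subgroup of the primitive group $\Lambda$, and is transitive. Since $\Gamma_x\le\Gamma''$, it follows that $|Kx|\ge k\ge m$.

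Now let $\Gamma'$ act on $V$. Let $\Gamma^1$ be the stabiliser of the first row, and $\Gamma^2$ the stabiliser of a point in that row. Since $\rho m\le k$, both have index at most $n$ in $\Gamma$. The core of $\Gamma^2$ in $\Gamma'$ is $M$.

The core of $\Gamma^1$ in $\Gamma'$ has index at most $n\rho!$ in $\Gamma$, so it is generated at length $2n\rho!$. The core of $\Gamma^2$ in $\Gamma^1$ has quotient $\Alt(m)$ or $\Sym(m)$, so it is generated at length $2n(2D(m)+1)$. Both cores contain $M$, and hence map onto $Q_i$. Since $\rho\le\log_2n$, the last claim follows from Lemma \ref{combine}(ii) applied to $\Gamma'\ge\Gamma^1>\Gamma^2$, omitting the first step when $\rho=1$.
\end{proof}

\begin{corollary}[Descent]\label{descent}
Suppose that $B(L)$ contains an $r$-frame on $Z$ with $r\ge16\log_2n$, and that every orbit of $N_{nL}(Z)$ has size at most $n'$. Then
$$\diam(G,A)\le L\exp(O(\log^2n))D(n').$$
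\end{corollary}

\begin{proof}
By \eqref{kernel} and Lemma \ref{layer}(iii), every large layer has $m\le n'$. For each $x$, Lemma \ref{layer} excludes at most $\log_5n+\frac83\log_2n\le r/4$ indices in total. The other indices are covered by every kernel at $x$ at cost $\exp(O(\log^2n))D(n')$. Apply Lemma \ref{criterion}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{main-sec}

We maintain a list $P$ of length $p$ and a scale $\ell$ such that
\begin{equation}\label{long}
|O_i(\ell)|\ge np^{-\eps}\qquad(1\le i\le p).
\end{equation}
To begin, take any list of $p_0:=\lceil10^6\log n\rceil$ points, and take $\ell:=2n^{p_0}$. By Lemma \ref{schreier}, $N_\ell(X)$ is the full pointwise stabiliser of $X$ in $G$ whenever $|X|\le p_0$. So \eqref{long} holds.

Given $(P,\ell)$, put $\ell^+:=n^5\ell$. Append points to the list, one at a time, for as long as some point has an orbit of size at least $np^{-\eps}$ under $N_{\ell^+}(X)$, where $X$ is the current list. The value of $p$ is not updated during this process. Let $P'$ be the set of appended points.

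If $p'\log n>\eps p\log p$, then the extended list satisfies \eqref{long} at scale $\ell^+$, and we repeat the procedure with it. Each repetition increases $\log\log p$ by $\gg1/\log n$. Since $p\le n$, we eventually reach a pair $(P,\ell)$ with $p'\log n\le\eps p\log p$. At that point
\begin{equation}\label{ell}
\log\ell\ll\log^2n\left(1+\log\frac{\log p}{\log p_0}\right)\ll\frac{\log^2n}{\log\log n}\log p.
\end{equation}

By Lemma \ref{unif1} and Proposition \ref{bochert}, the ball $B(n^3\ell)$ contains an $r$-frame on $Z:=P\cup P'$, with $r=\lfloor\eps p/5\rfloor\ge16\log_2n$. By construction, all orbits of $N_{\ell^+}(Z)$ have size at most $n':=\lfloor np^{-\eps}\rfloor$. Corollary \ref{descent} and \eqref{ell} give
\begin{equation}\label{rec}
\log\diam(G,A)\le C_1\frac{\log^2n}{\log\log n}\log p+\log D(n')
\end{equation}
for an absolute constant $C_1$.

Put $\phi(n):=\log^3n/\log\log n$. We have $\sqrt n\le n'<n$, and the function $\log^2n/\log\log n$ is increasing for large $n$. Hence
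$$\phi(n')\le\phi(n)-\eps\frac{\log^2n}{\log\log n}\log p.$$
Choose $C_2\ge C_1/\eps$ large enough to deal with bounded $n$. Then \eqref{rec} yields $\log D(n)\le C_2\phi(n)$ by induction on $n$. This proves Theorem \ref{main}.

\section{The inverse entropy theorem}\label{large-sec}

To prove Theorem \ref{large} we must treat large layers without using $D(m)$. The next lemma shows that, in the absence of chains, short words have little entropy in such a layer.

\begin{lemma}[Splitting]\label{split}
For every $c_1\ge1$ there is $c_2$ with the following property. Let $T\subset B(L)$, let $\Gamma=\langle T\rangle$ preserve a set $Z$, and let $K$ be the pointwise stabiliser of $Z$ in $\Gamma$. Let $(\Gamma',\Gamma'')$ be a large layer at a point $x$, with primitive group $\Lambda$. Suppose that there is no chain of length $s$ over $Z$ at scale $n^{c_2}L$. Then the elements of $K\cap\Gamma'$ of length at most $n^{c_1}$ have at most $\exp(O(s\log^3n))$ distinct images in $\Lambda$.
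\end{lemma}

Here layers and lengths are defined as in Section \ref{support-sec}, but $T$ need not be a frame.

\begin{proof}
For $X\subset\Omega$, let $K(X)$ be the group generated by the elements of $K\cap\Gamma'$ that have length at most $n^{c_2}$ and fix $X$ pointwise. It is contained in $N_{n^{c_2}L}(Z\cup X)$, and it acts on $V$. Say that $X$ \emph{splits} a row of $V$ if no orbit of $K(X)$ contains more than half of that row.

We first show that some $X$ with $|X|<s$ splits the first row. Suppose not. For each such $X$, let $F(X)$ be the intersection of the first row with the orbit of $K(X)$ that contains more than half of it. Then $F(X')\subset F(X)$ whenever $X\subset X'$ and $|X'|<s$.

The orbit $\Gamma'x$ maps equivariantly onto $\Gamma'/\Gamma''$. So each $y\in\Gamma'x$ has a label $S(y)\subset V$, consisting of $t\le m/2$ points in each row, and $S(gy)=gS(y)$ for $g\in\Gamma'$. If $S(y)$ meets $F(X)$, then $K(X)$ moves $y$, since otherwise $S(y)$ would contain $F(X)$. In particular $y\notin Z\cup X$.

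Choose $y_1\in\Gamma'x$ and $v_1\in S(y_1)\cap F(\emptyset)$. Write $X_i:=\{y_1,\dots,y_i\}$. Suppose that $i<s$ and that we have found $y_i$ and $v_i\in S(y_i)\cap F(X_{i-1})$. Pick $v_{i+1}\in F(X_i)\subset F(X_{i-1})$, choose $g\in K(X_{i-1})$ with $gv_i=v_{i+1}$, and put $y_{i+1}:=gy_i$. Then $v_{i+1}\in S(y_{i+1})\cap F(X_i)$. The points $y_1,\dots,y_s$ form a chain over $Z$, which is a contradiction.

Fix a set $X$ with $|X|<s$ that splits the first row. The group $\Gamma'$ is generated at length $2n$, and is transitive on the ordered pairs $(v,v')$ of distinct points of $V$ that share a row. Take a random $h\in\Gamma'$ of length $n^{O(1)}$ as in Lemma \ref{mix}(i). For each such pair, with probability at least $1/(4\rho)$ the points $hv$ and $hv'$ lie in the first row and in different orbits of $K(X)$. By a union bound, there are $O(\rho\log n)$ elements $h_j$ of length $n^{O(1)}$ such that every pair is separated in this way by some $h_j$. Let $X^*:=\bigcup_jh_j^{-1}X$, so that $|X^*|\ll s\log^2n$.

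Suppose that $w\in K\cap\Gamma'$ has length at most $2n^{c_1}$, preserves each row, and fixes $X^*$ pointwise. If $c_2$ is large enough, then $h_jwh_j^{-1}\in K(X)$ for all $j$. So $h_jv$ and $h_jwv$ lie in the same orbit of $K(X)$, for all $j$ and $v$. This forces $wv=v$ for all $v\in V$.

Thus the image in $\Lambda$ of an element of $K\cap\Gamma'$ of length at most $n^{c_1}$ is determined by its action on the rows and its restriction to $X^*$. There are at most $\rho!\,n^{|X^*|}$ possibilities.
\end{proof}

\begin{proposition}[Inverse theorem for entropy increments]\label{inverse}
There is an absolute constant $c\ge5$ with the following property. Let $p\ge\log^{11}n$, let $P$ be made of at most $3\sqrt p$ chains at scale $\ell$, and put $\ell^+:=n^c\ell$. Suppose that there is no chain of length $\lceil\sqrt{p+p'}\rceil$ over $P\cup P'$ at scale $\ell^+$, and that
\begin{equation}\label{small}
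\Ent_{\ell^+}(P)-\Ent_\ell(P)+p'\log n\le\eps p\log p.
\end{equation}
Then $\diam(G,A)\le\ell\exp(O(\log^2n))$.
\end{proposition}

\begin{proof}
By Lemma \ref{unif2} and Proposition \ref{bochert}, there is an $r$-frame $T\subset B(L)$ on $Z:=P\cup P'$, with $L:=n^3\ell$ and $r=\lfloor\eps p/5\rfloor$. We use the notation of Section \ref{support-sec}. Put $s:=\lceil\sqrt{p+p'}\rceil$. By \eqref{small} we have $p'\le p$, so $s\ll\sqrt p$.

Fix $x$ and a large layer $(\Gamma',\Gamma'')$ at $x$, with kernel $M$, primitive group $\Lambda$ and degree $k$. Let $J$ be the set of $i\in I(x)$ such that $\pi_i$ is trivial on all elements of $M$ of length at most $2r$.

Let $i\in I(x)\setminus J$, so that $\pi_i(w)\ne1$ for some $w\in M$ of length at most $2r$. The group $\Gamma'$ covers $i$ at cost $120n$, and $Q_i$ is simple. Taking products of conjugates of $w$ by elements of $\Gamma'$, we see that $M$ covers $i$ at cost $O(n)$. We claim that
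\begin{equation}\label{J}
|J|\ll s\log^4n.
\end{equation}

Lift each element of $Q_J$ to an element of $\Gamma$ of length at most $r$. At least $60^{|J|}/n$ of these lifts lie in one left coset of $\Gamma'$. Multiplying them on the left by the inverse of one of them gives a set $U\subset\Gamma'$ of elements of length at most $2r$. For distinct $u,u'\in U$, the quotient $u^{-1}u'$ has length at most $2r$ and has non-trivial image under $\pi_J$, so it is not in $M$. Thus $U$ maps injectively to $\Lambda$.

The group $K\cap\Gamma'$ has index at most $n$ in $K$, so it is generated at length $2n^2$. Its image in $\Lambda$ is transitive by Lemma \ref{layer}(iii). Lemma \ref{mix}(ii) provides elements $\kappa_1,\dots,\kappa_q\in K\cap\Gamma'$ of length $n^{O(1)}$, with $q\ll\log n$, whose images generate a transitive subgroup of $\Lambda$. The centraliser of a transitive group of degree $k$ has order at most $k$. Hence the map
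$$u\mapsto(u\kappa_1u^{-1}M,\dots,u\kappa_qu^{-1}M)$$
from $U$ to $\Lambda^q$ is at most $k$-to-one.

The elements $u\kappa_ju^{-1}$ lie in $K\cap\Gamma'$ and have length at most $n^{c_1}$, for an absolute constant $c_1$. Take $c\ge c_2+3$, where $c_2$ is given by Lemma \ref{split}. That lemma then shows that
$$60^{|J|}/n\le k\exp(O(qs\log^3n)),$$
which proves \eqref{J}.

We treat the small layers by Lemma \ref{layer}(i) and (ii). There are at most $\log_2n$ layers at $x$. So all but $O(\sqrt p\log^5n)$ indices are covered by every kernel at $x$ at cost $\exp(O(\log^2n))$. Since $p\ge\log^{11}n$, the number of exceptions is at most $r/4$. The result follows from Lemma \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Apply Lemma \ref{split} with $T=A$, $Z=\emptyset$ and $s=\lceil\log^{11}n\rceil$ to the layer $(G,G_x)$, whose primitive group is $G$ itself. Since $\log|A|\ge\log^{15}n$, the conclusion of that lemma fails. So there is a chain $P$ of length $s$ over $\emptyset$ at some scale $\ell=n^{O(1)}$.

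We iterate the following step, starting from this pair $(P,\ell)$. Put $\ell^+:=n^c\ell$. While the current list $X$ has a chain of length $\lceil\sqrt{|X|}\rceil$ over it at scale $\ell^+$, append such a chain. Let $P'$ be the set of appended points. If \eqref{small} holds, we stop. Otherwise we replace $P$ by the extended list and $\ell$ by $\ell^+$.

Each appended chain increases $\sqrt{|X|}$ by at least $1/3$. So $P$ is always made of at most $3\sqrt p$ chains at the current scale. When we stop, Proposition \ref{inverse} applies.

To count the steps, consider
$$\Psi:=p\log n+\Ent_\ell(P),$$
which lies between $p\log n$ and $2p\log n$. In particular $\log\Psi\le3\log p$. At a step where \eqref{small} fails, $\Psi$ increases by at least the left-hand side of \eqref{small}, and hence by at least
$$\eps p\log p\ge\frac{\eps\Psi\log\Psi}{6\log n}.$$
Thus $\log\log\Psi$ increases by $\gg1/\log n$. Since $\Psi\le2n\log n$, we stop after $O(\log n\log\log n)$ steps. At that time $\log\ell\ll\log^2n\log\log n$, and the theorem follows.
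\end{proof}

\appendix

\section{Basic properties of entropy and of words}

For a random variable $X$ with finite range, the Shannon entropy is
$$\Ent(X):=\sum_x\P(X=x)\log\frac1{\P(X=x)},$$
and $\Ent(X\mid Y):=\sum_y\P(Y=y)\Ent(X\mid Y=y)$. We used three standard facts, all found in \cite[Appendix A]{tao}. Entropy is at most the logarithm of the size of the range, with equality for the uniform distribution. Further conditioning cannot increase entropy. Finally, there is the chain rule
$$\Ent(X_1,\dots,X_p)=\sum_{i=1}^p\Ent(X_i\mid X_1,\dots,X_{i-1}).$$

\begin{lemma}[Schreier]\label{schreier}
Let $\Gamma=\langle T\rangle$ and $\Gamma'\le\Gamma$. If every left coset of $\Gamma'$ contains a word of length at most $d$ in $T\cup T^{-1}$, then $\Gamma'$ is generated by words of length at most $2d+1$. In particular, a subgroup of index $k$ is generated by words of length at most $2k$.
\end{lemma}

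\begin{proof}
Choose coset representatives $u$ of length at most $d$, with $1$ representing $\Gamma'$. The elements $(u')^{-1}tu$, where $t\in T\cup T^{-1}$ and $u'$ represents $tu\Gamma'$, generate $\Gamma'$. For a subgroup of index $k$ one can take $d=k-1$.
\end{proof}

\begin{lemma}[Random words]\label{mix}
Let $\langle T\rangle$ act transitively on a set of size $k\ge2$.
\begin{itemize}
\item[(i)] There is a random word $w$ of length $O(k^4)$ in $T\cup T^{-1}$ such that $\P(wv=v')\ge1/(2k)$ for all points $v,v'$.
\item[(ii)] There are $O(\log k)$ words of length $O(k^4)$ that generate a transitive group.
\end{itemize}
\end{lemma}

\begin{proof}
Using a spanning tree, retain at most $k-1$ elements of $T$ that still generate a transitive group. The lazy random walk on these elements and their inverses has a symmetric irreducible transition matrix, whose non-zero entries are at least $1/(4k)$. Its spectral gap is therefore $\gg k^{-3}$, and (i) follows.

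For (ii), suppose that the words chosen so far generate a group with $j\ge2$ orbits. At least $j-1$ of these have size at most $k/2$, and $w$ fails to preserve each of them with probability at least $1/4$. So adjoining some value of $w$ reduces the number of orbits by at least $(j-1)/8$. After $O(\log k)$ such steps only one orbit remains.
\end{proof}

\end{document}
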